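# Stochastic evolution equations with Lévy noise and an arbitrary generator: càdlàg paths, maximal inequalities and large deviations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that stochastic convolutions of Lévy noise with an arbitrary $C_0$-semigroup on a Hilbert space have càdlàg paths and satisfy the Bichteler–Jacod maximal inequality for every $p>2$. We deduce a sample path large deviation principle in the supremum norm for semilinear equations with multiplicative Lévy noise. Nothing is assumed about the generator, and the moment condition on the noise is necessary. The results extend to cylindrical noise under a polynomial smoothing condition. Finally, we show that this condition cannot be weakened to mere existence of the solution: there is a Hilbert space valued solution of $dX=AX\,dt+dW$ that is almost surely unbounded on every interval.

## 1. Introduction

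Let $A$ generate a $C_0$-semigroup $S$ on a Hilbert space $H$, and let $L$ be a Lévy process. Święch and Zabczyk [SZ] studied

$$dX^\varepsilon=(AX^\varepsilon+F(X^\varepsilon))\,dt+G(X^\varepsilon(t-))\,dL^\varepsilon,\qquad L^\varepsilon(t)=\varepsilon L(t/\varepsilon).\tag{1}$$

They proved a large deviation principle (LDP) at a single time, in a larger space into which $H$ embeds compactly. They assumed that $S$ is contractive, $G$ is bounded, and $F,G$ are Lipschitz in a weak norm. They left open the LDP in path space and the inclusion of a Gaussian part. For a general generator, a more basic question comes first: do solutions have càdlàg paths at all?

### Previous results

*Paths with jumps.* Càdlàg paths and maximal inequalities are known for quasi-contractive semigroups, meaning $\|S(t)\|\le e^{\omega t}$, and for semigroups that reduce to this case by renorming or dilation [Ko, HS, MPR]. Recent work still assumes quasi-contractivity [BCJR, CCFM]. Linear equations with cylindrical jump noise are studied in [B+, PZ].

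For Wiener noise, the factorization method of Da Prato, Kwapień and Zabczyk [DKZ] treats every semigroup. It produces continuous paths, so it cannot handle jumps. Veraar and van Winden [VW] recently showed that Kotelenez's $L^2$ maximal inequality is false for general semigroups. They also proved continuity for Wiener integrands with a deterministic square integrable bound. To my knowledge, it was unknown even whether $\int_0^tS(t-s)\,dL(s)$ always has a càdlàg version when $L$ is $H$-valued.

*Large deviations.* De Acosta [dA] proved the LDP for $L^\varepsilon$ itself, and Peszat [Pe] treated Wiener noise. The weak convergence method [BDM, BCD] gave path space results with jumps, including those for coercive variational equations in [WZZ] and for mild solutions in [Da]. The proof in [Da] takes $S$ contractive and uses a maximal inequality that fails for general $S$ by [VW]. Both [Da] and [WZZ] require integrability of $e^{\delta\ell^2}$, where $\ell$ bounds the jump size. They allow monotone non-Lipschitz drifts, which are not treated here.

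*Cylindrical Wiener noise.* The equation $dX=AX\,dt+dW$ has an $H$-valued solution exactly when $\int_0^1\|S(t)\|_{HS}^2dt<\infty$. The solution is continuous if the integral stays finite with an extra weight $t^{-\alpha}$, $\alpha>0$ [DKZ]. To my knowledge, it has remained open whether the weight can be dropped. The discontinuous examples in [I+] have unbounded noise covariance, and those in [VW] have random integrands.

### What is new

1. Càdlàg paths and maximal inequalities with jumps hold for **every** $C_0$-semigroup (Theorem 1, Corollary 2).
2. The path space LDP for (1) holds for **every** generator, in the supremum norm of $H$, with a Gaussian part, under a sharp moment condition (Theorem 3, Corollary 4).
3. The weight in the theorem of [DKZ] **cannot** be dropped (Theorem 5).

The main tool is a chaining inequality that removes jumps of a different size at each dyadic scale. Scale-dependent truncation comes from empirical process theory [Os], and chaining is applied to Wiener convolutions in [VW]. The passage to the LDP follows Azencott's scheme [Az]. Theorem 5 uses lacunary multipliers on a conditional basis, as in [BC, VW], combined with fast rotations in blocks of high dimension.

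## 2. Results

We work on $[0,1]$; any other bounded interval follows by rescaling. Let $H,U$ be real separable Hilbert spaces, let $S$ be any $C_0$-semigroup on $H$, and put $M=\sup_{t\le1}\|S(t)\|$.

A filtered probability space satisfying the usual conditions carries a cylindrical Wiener process $W$ on $U$ and a Poisson random measure $N$ with intensity $ds\,\nu(dz)$. Here $\nu$ is $\sigma$-finite on a standard Borel space $Z$. The compensated measure is $\tilde N$.

A *pair* $f=(b,g)$ consists of $b\in\mathcal L(U,H)$ and a measurable $g:Z\to H$. Operators on $H$ act on both components. An *integrand* is a predictable process of pairs. We write

$$|f|^2=\|b\|_{HS}^2+\|g\|_{L^2(\nu)}^2\in[0,\infty],\qquad \int f\,d\xi=\int b\,dW+\iint g\,d\tilde N .$$

**Theorem 1.** *Let $2\le m<p<\infty$ and $0\le\gamma<\frac12-\frac1p$. Let $f=(b,g)$ be an integrand and $\rho\ge0$ a finite predictable process such that*

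$$|S(t)f_s|\le t^{-\gamma}\rho_s\quad(0<t\le1),\qquad \|g_s\|_{L^m(\nu)}\le\rho_s,$$

$$\Xi:=\mathbb E\int_0^1\big(\rho_s^p+\|g_s\|^p_{L^p(\nu)}\big)ds<\infty .$$

*Then $X(t)=\int_0^tS(t-s)f_s\,d\xi_s$ has a càdlàg version. It jumps by $g_t(z)$ at each atom $(t,z)$ of $N$, has no other jumps, and satisfies*

$$\mathbb E\sup_{t\le1}\|X(t)\|^p\le C(p,m,\gamma,M)\,\Xi.$$

Taking $\gamma=0$, $m=2$ and $\rho=M|f|$ gives, for every $p>2$,

$$\mathbb E\sup_{t\le1}\|X(t)\|^p\le C_{p,M}\,\mathbb E\int_0^1\Big(\|b_s\|_{HS}^p+\|g_s\|_{L^2(\nu)}^p+\|g_s\|_{L^p(\nu)}^p\Big)ds.\tag{2}$$

This is the Bichteler–Jacod inequality of [MPR] without quasi-contractivity. It is false for $p=2$ by [VW].

**Corollary 2.** *Let $L$ be any Lévy process in $U$.*

*(a) If $\Phi$ is a predictable $\mathcal L(U,H)$-valued process with $\int_0^1\|\Phi_s\|^pds<\infty$ a.s. for some $p>2$, then $\int_0^tS(t-s)\Phi_s\,dL(s)$ has a càdlàg version, with jumps $\Phi\,\Delta L$.*

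*(b) If $F:H\to H$ and $G:H\to\mathcal L(U,H)$ are Lipschitz, then (1) has a unique càdlàg mild solution from every initial point.*

### Large deviations

Fix $\gamma\in[0,\frac12)$, $m\ge2$ and a measurable $\ell:Z\to[0,\infty)$ such that

$$\int_Z\ell^me^{\lambda\ell}\,d\nu<\infty\quad\text{for all }\lambda>0.\tag{3}$$

For a pair $f$, let $[f]$ be the least $a\in[0,\infty]$ such that

$$|S(t)f|\le at^{-\gamma}\quad(0<t\le1),\qquad \|g(z)\|\le a\ell(z)\quad(z\in Z).$$

Let $F:H\to H$, and let $\Gamma$ be a measurable map from $H$ to pairs. Assume that for some $K>0$,

$$[\Gamma(0)]<\infty,\qquad \|F(x)-F(y)\|+[\Gamma(x)-\Gamma(y)]\le K\|x-y\|.\tag{4}$$

Let $N^\varepsilon$ have intensity $\varepsilon^{-1}ds\,\nu(dz)$, and put $\int f\,d\xi^\varepsilon=\sqrt\varepsilon\int b\,dW+\varepsilon\iint g\,d\tilde N^\varepsilon$. For initial points $x_\varepsilon\to x_0$, consider

$$X^\varepsilon(t)=S(t)x_\varepsilon+\int_0^tS(t-s)F(X^\varepsilon(s))\,ds+\int_0^tS(t-s)\Gamma(X^\varepsilon(s-))\,d\xi^\varepsilon_s.\tag{5}$$

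A *control* $c=(u,\varphi)$ consists of $u\in L^2(0,1;U)$ and a measurable $\varphi\ge0$ on $[0,1]\times Z$ with

$$J(c)=\frac12\int_0^1\|u\|^2ds+\int_0^1\!\!\int_Z(\varphi\log\varphi-\varphi+1)\,d\nu\,ds<\infty .$$

Put $\int f\,dc=\int bu\,ds+\iint g(\varphi-1)\,d\nu\,ds$. Let $x^c$ solve (5) with $x_0,c$ in place of $x_\varepsilon,\xi^\varepsilon$. Let $\mathbb D$ be the space of càdlàg paths in $H$, with the $\sigma$-field generated by evaluations.

**Theorem 3.** *Assume (3) and (4). Then (5) has a unique càdlàg solution, and each control determines a unique continuous path $x^c$. The function $\mathcal I(y)=\inf\{J(c):x^c=y\}$ has compact level sets in $C([0,1];H)$. For measurable $\mathcal B\subset\mathbb D$,*

$$-\inf_{\mathcal B^\circ}\mathcal I\le\liminf_{\varepsilon\to0}\varepsilon\log\mathbb P(X^\varepsilon\in\mathcal B)\le\limsup_{\varepsilon\to0}\varepsilon\log\mathbb P(X^\varepsilon\in\mathcal B)\le-\inf_{\overline{\mathcal B}}\mathcal I,$$

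*where interior and closure refer to the supremum norm.*

**Corollary 4.** *In Corollary 2(b), let $X^\varepsilon(0)=x_0$ and suppose that*

$$\mathbb Ee^{\lambda\|L(1)\|}<\infty\quad\text{for all }\lambda>0.\tag{6}$$

*Let $\Lambda^*$ be the Legendre transform of $\Lambda(h)=\log\mathbb Ee^{\langle h,L(1)\rangle}$. Then the LDP of Theorem 3 holds for (1), with*

$$\mathcal I(y)=\inf\Big\{\int_0^1\Lambda^*(v_s)\,ds:\ v\in L^1(0,1;U),\ y'=Ay+F(y)+G(y)v,\ y(0)=x_0\Big\},$$

*where the equation is understood in the mild sense.*

*Conversely, suppose that $\|G(x)z\|\ge a\|z\|$ for all $x,z$ and some $a>0$. If $X^\varepsilon$ satisfies an LDP at speed $1/\varepsilon$ with compact level sets, even just in the Skorokhod topology, then (6) holds.*

Condition (6) is the moment assumption of [SZ]. Evaluating at time $1$ gives their theorem in the norm topology of $H$, without the lower semicontinuous envelope in their rate function.

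*Example.* Let $Ae_n=-n^2e_n$ in an orthonormal basis, with noise $\sum_n a_nL_ne_n$. Here the $L_n$ are independent copies of a nonzero centered pure jump Lévy process satisfying (6). If $a_n\not\to0$, the solution has no càdlàg version [B+]. If $a_n=O(n^{-\delta})$ for any $\delta>0$, Theorems 1 and 3 apply with $\gamma=1/4$ and $m>\max(2,1/\delta)$, although the noise need not be $H$-valued.

The last result shows that $t^{-\gamma}$ cannot be replaced by an arbitrary square integrable function, even without jumps.

**Theorem 5.** *There is a $C_0$-semigroup $S$ on a separable Hilbert space $H$ with $\int_0^\infty\|S(t)\|_{HS}^2dt<\infty$ and the following property. Let $W$ be a cylindrical Wiener process on $H$ and $X(t)=\int_0^tS(t-s)\,dW(s)$. For every $y$ in a dense $G_\delta$ subset of $H$, almost surely,*

$$\sup_{t\in\mathbb Q\cap(a,b)}|\langle X(t),y\rangle|=\infty\qquad\text{for all }0\le a<b.$$

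*In particular, $X$ has no continuous, weakly continuous or locally bounded version.*

## 3. Path regularity

We use the Burkholder–Kunita inequality for ordinary Hilbert space valued integrals (see [MR]): for $p\ge2$,

$$\mathbb E\Big\|\int_0^1f\,d\xi\Big\|^p\le C_p\,\mathbb E\Big[\Big(\int_0^1|f_s|^2ds\Big)^{p/2}+\int_0^1\|g_s\|_{L^p(\nu)}^pds\Big].\tag{7}$$

### The chaining inequality

Let $\mathcal D_j$ be the family of dyadic intervals $(s,t]\subset[0,1]$ of length $2^{-j}$, and write $t_j=2^{-j}\lfloor2^jt\rfloor$.

Let $f$ be as in Theorem 1. Let $E_n\supset E_{n+1}\supset\cdots$ be predictable subsets of $\Omega\times[0,1]\times Z$ such that $\|g\|$ is $\mathbb P\otimes ds\otimes\nu$-integrable outside each $E_j$. Define

$$Y_j(s,t)=\int_s^tS(t-r)(b_r,g_r1_{E_j})\,d\xi_r,\qquad \alpha_j=\max_{(s,t]\in\mathcal D_j}\|Y_j(s,t)\|,$$

$$\beta_j=\max_{I\in\mathcal D_j}\int_{I\times Z}\|g\|1_{E_j\setminus E_{j+1}}\,(dN+d\nu\,ds).$$

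**Lemma 6.** *Almost surely, for every dyadic $t\in[0,1]$,*

$$\|Y_n(t_n,t)\|\le M\sum_{j\ge n}(\alpha_{j+1}+\beta_j).$$

*Proof.* Separate the jumps in $E_j\setminus E_{j+1}$ and split the remaining integral at $t_{j+1}$:

$$Y_j(t_j,t)=Y_{j+1}(t_{j+1},t)+S(t-t_{j+1})Y_{j+1}(t_j,t_{j+1})+\int_{t_j}^t\!\int_Z S(t-s)g1_{E_j\setminus E_{j+1}}\,d\tilde N .$$

The interval $(t_j,t_{j+1}]$ is empty or belongs to $\mathcal D_{j+1}$, so the second term has norm at most $M\alpha_{j+1}$. The third is a pathwise integral, of norm at most $M\beta_j$. Iterate, and note that $t_j=t$ for large $j$. ∎

From now on, let $r_j=2^{-j(1-2\gamma)/(2m)}$. Then

$$r_j^{-m}\le2^{j/2},\qquad r_j^{-2}\le2^{j(1-2\gamma)}.\tag{8}$$

### Proof of Theorem 1

Let $E_0$ be the whole space and $E_j=\{\|g_s(z)\|\le r_j\rho_s\}$ for $j\ge1$. The hypotheses and (8) give, for $j\ge0$,

$$\mathbb E\iint\|g\|^p1_{E_j}\,d\nu\,ds\le r_j^{p-m}\Xi,\qquad \int_Z\|g_s\|1_{E_j^c}\,d\nu\le r_j^{1-m}\rho_s\le2^{j/2}\rho_s.\tag{9}$$

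*Moment bounds.* Put $\kappa=\frac12-\frac1p-\gamma>0$. Hölder's inequality gives

$$\Big(\int_s^t(t-r)^{-2\gamma}\rho_r^2\,dr\Big)^{p/2}\le C(t-s)^{\kappa p}\int_s^t\rho_r^p\,dr.\tag{10}$$

Bound the maximum in $\alpha_j^p$ by a sum. By (7), (9) and (10),

$$\mathbb E\alpha_j^p\le C(2^{-j\kappa p}+r_j^{p-m})\,\Xi.$$

Next let $h=\|g\|1_{E_j\setminus E_{j+1}}$ on $I\times Z$, where $I\in\mathcal D_j$, and take norms with respect to $d\nu\,ds$. Since $\|h\|_2\le\|h\|_1+\|h\|_p$, inequality (7) gives

$$\mathbb E\Big(\int h\,(dN+d\nu\,ds)\Big)^p\le C\,\mathbb E(\|h\|_1^p+\|h\|_p^p).$$

By (9) and Hölder's inequality, $\|h\|_1^p\le2^{(j+1)p/2}2^{-j(p-1)}\int_I\rho^pds$. Summing over $I$ yields

$$\mathbb E\beta_j^p\le C(2^{-j(p/2-1)}+r_j^{p-m})\,\Xi.$$

Both bounds decay geometrically. Hence $\delta_n=M\sum_{j\ge n}(\alpha_j+\beta_j)$ satisfies $\mathbb E\delta_0^p\le C\Xi$, and $\delta_n\to0$ a.s.

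*Construction of the version.* Define

$$X_n(t)=S(t-t_n)Y_n(0,t_n)+\int_0^t\!\int_ZS(t-s)g1_{E_n^c}\,d\tilde N .$$

The first term is càdlàg, with jumps of norm at most $\alpha_n$. By (9), the second is an absolutely convergent pathwise integral. Dominated convergence shows that it is càdlàg, with jumps $g1_{E_n^c}$ at the atoms of $N$.

By Lemma 6, $\|X(t)-X_n(t)\|=\|Y_n(t_n,t)\|\le\delta_n$ for all dyadic $t$. By right continuity, $(X_n)$ is therefore a.s. uniformly Cauchy on $[0,1]$. Its limit is càdlàg and equals $X$ at dyadic times. It has the asserted jumps, because $\alpha_n\to0$ and $\bigcap_nE_n=\{g=0\}$.

For $t'\downarrow t$ we have $X(t')=S(t'-t)X(t)+Y_0(t,t')\to X(t)$ in $L^2(\Omega;H)$, by (10). So the limit is a version of $X$. Finally, Lemma 6 with $n=0$ and the identity $\|X(1)\|=\alpha_0$ give $\sup_t\|X(t)\|\le\delta_0$. ∎

**Locality.** If two integrands agree on $[0,\tau]$ for a stopping time $\tau$, their càdlàg convolutions agree on $[0,\tau]$. Indeed, for fixed $t$ they agree a.s. on $\{t\le\tau\}$. They therefore agree on $[0,\tau)$, and their jumps at $\tau$ coincide by Theorem 1.

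### Proof of Corollary 2

(a) Use the Lévy–Itô decomposition. The drift and the jumps of norm greater than $1$ give pathwise convolutions, which are càdlàg. For the remainder, stop when $\int_0^t\|\Phi\|^pds$ reaches $k$, apply Theorem 1 as in (2), and let $k\to\infty$.

(b) If $L$ has bounded jumps, (2) gives

$$\mathbb E\sup_{t\le t'}\Big\|\int_0^tS(t-s)\Phi_s\,dL(s)\Big\|^p\le C\int_0^{t'}\mathbb E\|\Phi_s\|^pds.\tag{11}$$

Picard iteration gives existence. Stopping, locality and Gronwall's lemma give uniqueness up to any stopping time. For general $L$, delete the jumps of norm greater than $k$. The resulting solutions are consistent before the first deleted jump, and a.s. no jump is deleted once $k$ is large. ∎

## 4. Exponential estimates

Assume (3) and (4). Let $\psi(a)=e^a-1-a$ and

$$\Psi_\lambda(f)=\int_0^1\Big(\frac{\lambda^2}2\|b_s\|_{HS}^2+\int_Z\psi(\lambda\|g_s\|)\,d\nu\Big)ds.$$

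**Lemma 7.** *If $\Psi_\lambda(f)\le B$ a.s. for a constant $B$, then*

$$\mathbb P\Big(\Big\|\int_0^1 f\,d\xi^\varepsilon\Big\|>a\Big)\le2e^{(B-\lambda a)/\varepsilon},\qquad \Big\|\int_0^1f\,dc\Big\|\le\frac{B+J(c)}\lambda .\tag{12}$$

*Proof.* For the first bound we follow Pinelis [Pi]. The function $\chi(x)=\cosh\|x\|$ satisfies $D^2\chi(x)(y,y)\le\chi(x)\|y\|^2$ and $\chi(x+y)\le\chi(x)e^{\|y\|}$. Taylor's formula then gives

$$\chi(x+y)-\chi(x)-D\chi(x)y\le\chi(x)\psi(\|y\|).$$

By Itô's formula, $\chi\big(\frac\lambda\varepsilon\int_0^tf\,d\xi^\varepsilon\big)\exp(-\Psi_\lambda(f1_{[0,t]})/\varepsilon)$ is a positive local supermartingale starting at $1$. Apply Markov's inequality.

The second bound follows from Young's inequalities $aa'\le(a^2+a'^2)/2$ and $a|\varphi-1|\le\psi(a)+\varphi\log\varphi-\varphi+1$, for $a\ge0$. These also show that the integral converges absolutely. ∎

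Suppose that $[f_s]\le1$ for all $s$, and let $I\subset[0,t]$ be an interval. Use $\psi(a)\le a^2e^a/2$ on $\{\ell\le1\}$ and (3) on $\{\ell>1\}$ to get

$$\Psi_\lambda\big(1_IS(t-\cdot)f\big)\le C_\lambda|I|^{1-2\gamma}.\tag{13}$$

Hence

$$\Big\|\int_s^tS(t-r)f_r\,dc_r\Big\|\le\omega_c(t-s),\qquad \omega_c(h):=\inf_{\lambda>0}\frac{C_\lambda h^{1-2\gamma}+J(c)}\lambda,\tag{14}$$

and $\omega_c(h)\to0$ as $h\to0$.

**Well-posedness in Theorem 3.** By (14), $y(t)=\int_0^tS(t-r)f_r\,dc_r$ is within $\omega_c(h)$ of the continuous function $S(t-s)y(s)$ on each interval $[s,s+h]$. So $y$ is continuous. The map defining $x^c$ is a contraction on continuous paths over intervals of length $h$ as soon as $K(Mh+\omega_c(h))<1$. Thus $x^c$ exists and is unique.

For (5), apply Theorem 1 to $(\sqrt\varepsilon\, b,\varepsilon g)$ and the measure $\nu/\varepsilon$, with large $p$ and $\rho_s=C_\varepsilon[f_s]$. This gives the analogue of (11) with $[f_s]$ in place of $\|\Phi_s\|$. Existence and uniqueness follow as before.

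Call a family of events $\mathcal A_\varepsilon$ **$R$-negligible** if $\limsup_{\varepsilon\to0}\varepsilon\log\mathbb P(\mathcal A_\varepsilon)\le-R$. Finite unions of such families are $R$-negligible.

**Lemma 8.** *Given $R,\delta>0$, the following holds for all sufficiently large $n$. For any integrands $f^\varepsilon$ with $[f^\varepsilon_s]\le1$, the events*

$$\Big\{\sup_{t\le1}\Big\|\int_{t_n}^tS(t-s)f^\varepsilon_s\,d\xi^\varepsilon_s\Big\|>\delta\Big\}$$

*are $R$-negligible.*

*Proof.* Apply Lemma 6 to the noise $\xi^\varepsilon$, with $E_n$ the whole space and $E_j=\{\ell\le r_j\}$ for $j>n$. Below, $C$ does not depend on $n,j,\varepsilon$ or $f^\varepsilon$.

For $j>n$ take $\lambda=1/r_j$. Then $\lambda\|S(t)g\|\le M$ on $E_j$. By (8), each integrand appearing in $\alpha_j$ has $\Psi_\lambda\le Cr_j^{-2}2^{-j(1-2\gamma)}\le C$. Lemma 7 gives

$$\mathbb P(\alpha_j>\sqrt{r_j})\le2^{j+1}\exp\big((C-r_j^{-1/2})/\varepsilon\big).\tag{15}$$

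For $j\ge n$ and $a,\lambda>0$, the exponential formula for Poisson measures and the bound $\|g\|\le\ell$ give

$$\mathbb P(\beta_j>a)\le2^je^{(B_j(\lambda)-\lambda a)/\varepsilon},$$

where, by (8),

$$B_j(\lambda):=2^{1-j}\int_{E_j\setminus E_{j+1}}e^{\lambda\ell}d\nu\le3\cdot2^{-j/2}\int_{E_j}\ell^me^{\lambda\ell}d\nu .$$

For $j>n$ we have $B_j(1/r_j)\le C$, so (15) also holds for $\beta_j$. For $j=n$ take $a=\delta/(2M)$ and $\lambda=(R+1)/a$. By (3), $B_n(\lambda)\le1$ for large $n$. Then $\{\beta_n>\delta/(2M)\}$ is $R$-negligible.

Take $n$ also so large that $2M\sum_{j>n}\sqrt{r_j}\le\delta/2$ and $r_n^{-1/2}\ge C+R$. For $\varepsilon\le1$, the bounds (15) sum to at most

$$e^{-R/\varepsilon}\sum_{j>n}2^{j+1}\exp(C+R-r_j^{-1/2}),$$

and this series converges. Outside an $R$-negligible event, Lemma 6 therefore bounds the supremum over dyadic $t$ by $\delta$. Right continuity extends the bound to all $t$. ∎

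## 5. The large deviation principle

### Finite-dimensional observations of the noise

Choose sets $Z_i\uparrow Z$ of finite measure. A *test* is a real-valued deterministic integrand of one of two forms:

- $(\langle v_s,\cdot\rangle,0)$, with $v\in L^2(0,1;U)$;
- $(0,1_\Sigma)$, with $\Sigma\subset[0,1]\times Z_i$ measurable, for some $i$.

For a finite list $\mathbf k$ of tests, write $c(\mathbf k)$ and $\xi^\varepsilon(\mathbf k)$ for the vectors of their integrals. Such a list and an open set $O$ define a *box* $V=\{c:c(\mathbf k)\in O\}$. We write $\{\xi^\varepsilon\in V\}$ for the event $\{\xi^\varepsilon(\mathbf k)\in O\}$. Boxes are intersected by concatenating their lists. They generate a topology on the set of controls.

**Lemma 9.**

*(a) The set $\{J\le R\}$ is compact.*

*(b) If $c$ belongs to a box $V$, then $\liminf\varepsilon\log\mathbb P(\xi^\varepsilon\in V)\ge-J(c)$.*

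*(c) If finitely many boxes $V_i$ cover $\{J\le R\}$, then $\bigcap_i\{\xi^\varepsilon\notin V_i\}$ is $R$-negligible.*

*(d) Let $f$ be deterministic, with $\Psi_\lambda(f)<\infty$ for all $\lambda$. Then $c\mapsto\int f\,dc$ is continuous on $\{J\le R\}$. For every $c,R,\delta$ there is a box $V\ni c$ such that*

$$\Big\{\xi^\varepsilon\in V,\ \Big\|\int f\,d\xi^\varepsilon-\int f\,dc\Big\|>\delta\Big\}$$

*is $R$-negligible.*

*Proof.* (a) On $\{J\le R\}$, the component $u$ lies in a weakly compact ball. The restrictions of $\varphi$ to $[0,1]\times(Z_i\setminus Z_{i-1})$, with $Z_0=\emptyset$, are uniformly integrable. They therefore lie in weakly compact subsets of $L^1$. By convexity and Fatou's lemma, $J$ is lower semicontinuous for the product of these weak topologies. Integrals of tests are continuous for this product topology, so Tychonoff's theorem gives (a).

(b), (c) Both follow once we show that $\xi^\varepsilon(\mathbf k)$ satisfies the LDP with rate $y\mapsto\inf\{J(c):c(\mathbf k)=y\}$. By linearity and the contraction principle, we may assume that the functions $v$ are orthonormal and that the sets $\Sigma$ are disjoint and of positive measure. The coordinates are then independent scaled Gaussian and centered Poisson variables. Their rates are $y^2/2$ and, for a set of measure $\sigma$,

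$$(\sigma+y)\log(1+y/\sigma)-y\quad(y\ge-\sigma),\qquad+\infty\quad(y<-\sigma).$$

By the inequalities of Bessel and Jensen, the sum of these rates is the stated infimum.

(d) For each $\lambda$ there is a finite sum $f'=\sum h_ik_i$, with $h_i\in H$ and tests $k_i$, such that $\Psi_\lambda(f-f')\le1$. To find it, compose $b$ with finite rank projections. Approximate $g$ pointwise by simple functions of norm at most $2\|g\|$, each supported in some $[0,1]\times Z_i$. Then use dominated convergence.

By (12), $\|\int(f-f')\,dc\|\le(1+J(c))/\lambda$. Letting $\lambda\to\infty$ proves continuity on level sets.

For the last assertion, choose $\lambda$ with $\lambda\delta/3\ge1+R+J(c)$. Then $\|\int(f-f')\,dc\|\le\delta/3$, and $\{\|\int(f-f')\,d\xi^\varepsilon\|>\delta/3\}$ is $R$-negligible by (12). Take the box given by $O=\{y:\|\sum h_i(y_i-c(k_i))\|<\delta/3\}$. ∎

### The solution follows the control

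**Proposition 10.** *For every control $c$ and all $R,\delta>0$ there is a box $V\ni c$ such that $\{\xi^\varepsilon\in V,\ \|X^\varepsilon-x^c\|_\infty>\delta\}$ is $R$-negligible.*

*Proof.* Define

$$Y^\varepsilon(t)=\int_0^tS(t-s)\Gamma(x^c(s))\,(d\xi^\varepsilon_s-dc_s).$$

Since $[\Gamma(x^c(s))]$ is bounded, (14) gives

$$\|Y^\varepsilon(t)\|\le M\|Y^\varepsilon(t_n)\|+\Big\|\int_{t_n}^tS(t-s)\Gamma(x^c(s))\,d\xi^\varepsilon_s\Big\|+C\omega_c(2^{-n}).$$

Take $n$ large. Apply Lemma 8 to the middle term. Apply Lemma 9(d), whose hypothesis holds by (13), at the finitely many grid points. It follows that for every $\eta>0$ there is a box $V\ni c$ such that

$$\{\xi^\varepsilon\in V,\ \|Y^\varepsilon\|_\infty>\eta\}\quad\text{is $R$-negligible}.\tag{16}$$

Now choose a new $n$ such that $h=2^{-n}$ satisfies $MKh\le1/4$ and Lemma 8 holds with threshold $1/(4K)$. Put $\delta_i=\delta(8M)^{i-2^n}$ for $0\le i\le2^n$. Choose $V$ from (16) with $\eta=\delta_0/2$.

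Let $D=X^\varepsilon-x^c$. For $r\in(ih,(i+1)h]$ set

$$f^\varepsilon_r=\frac{\Gamma(X^\varepsilon(r-))-\Gamma(x^c(r))}{K\delta_{i+1}}\,1_{\{\|D(r-)\|\le\delta_{i+1}\}}.$$

Then $[f^\varepsilon_r]\le1$. On $\{\xi^\varepsilon\in V\}$, outside an $R$-negligible event, we have $\|Y^\varepsilon\|_\infty\le\eta$ and

$$\Big\|\int_{ih}^tS(t-r)f^\varepsilon_r\,d\xi^\varepsilon_r\Big\|\le\frac1{4K}\qquad\text{for all $i$ and }t\in[ih,(i+1)h].$$

The right endpoints are included because a.s. there is no jump at a grid point. We work on the event where these bounds hold, with $\varepsilon$ so small that $\|D(0)\|\le\delta_0$.

Let $s=ih$ and suppose that $\|D(s)\|\le\delta_i$. We claim that $\|D\|\le\delta_{i+1}$ on $[s,s+h]$. For $t\ge s$,

$$\begin{aligned}D(t)={}&S(t-s)D(s)+\int_s^tS(t-r)\big(F(X^\varepsilon(r))-F(x^c(r))\big)dr\\&+\int_s^tS(t-r)\big(\Gamma(X^\varepsilon(r-))-\Gamma(x^c(r))\big)d\xi^\varepsilon_r+Y^\varepsilon(t)-S(t-s)Y^\varepsilon(s).\end{aligned}$$

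If the claim fails, let $\tau=\inf\{t\ge s:\|D(t)\|>\delta_{i+1}\}\le s+h$. On $(s,\tau]$ the difference of the two $\Gamma$ terms equals $K\delta_{i+1}f^\varepsilon$. Right continuity and locality give

$$\delta_{i+1}\le\|D(\tau)\|\le M\delta_i+\tfrac14\delta_{i+1}+\tfrac14\delta_{i+1}+2M\eta\le\tfrac34\delta_{i+1},$$

a contradiction. Induction on $i$ gives $\|D\|_\infty\le\delta$. ∎

### Proof of Theorem 3

*Lower bound.* Apply Proposition 10 with $R>J(c)$. By Lemma 9(b), for every $\delta>0$,

$$\liminf\varepsilon\log\mathbb P(\|X^\varepsilon-x^c\|_\infty\le\delta)\ge-J(c).$$

This is the lower bound.

*Compact level sets.* Let $V$ be the box of Proposition 10 for $(c,R+1,\delta)$. Let $c'\in V$ satisfy $J(c')\le R$, and let $V'$ be the box for $(c',R+1,\delta)$. By Lemma 9(b), $\{\xi^\varepsilon\in V\cap V'\}$ is not $(R+1)$-negligible. So for some $\varepsilon$, with positive probability, $X^\varepsilon$ is within $\delta$ of both $x^c$ and $x^{c'}$. Hence $\|x^c-x^{c'}\|_\infty\le2\delta$.

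Thus $c\mapsto x^c$ is continuous on $\{J\le R\}$, and its image $\mathcal K_R$ is compact. So is $\{\mathcal I\le R\}=\bigcap_{R'>R}\mathcal K_{R'}$.

*Upper bound.* Let $0<R<\inf_{\overline{\mathcal B}}\mathcal I$. Choose $\delta>0$ smaller than the distance from $\mathcal K_R$ to $\overline{\mathcal B}$. Cover $\{J\le R\}$ by finitely many boxes given by Proposition 10 for controls in this set. That proposition and Lemma 9(c) show that $\{X^\varepsilon\in\mathcal B\}$ is $R$-negligible. ∎

### Proof of Corollary 4

Condition (6) is equivalent to $\int_{\|z\|>1}e^{\lambda\|z\|}\nu(dz)<\infty$ for all $\lambda$, where $\nu$ is the Lévy measure. Under (6), write

$$L(t)=\mu t+Q^{1/2}W(t)+\int_0^t\!\int_Uz\,d\tilde N,$$

with $Q$ of trace class. Apply Theorem 3 with $\gamma=0$, $m=2$, $\ell(z)=\|z\|$, drift $F+G\mu$, and $\Gamma(x)=(G(x)Q^{1/2},G(x)z)$. The path $x^c$ solves the stated controlled equation with

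$$v^c=\mu+Q^{1/2}u+\int_Uz(\varphi-1)\,d\nu\in L^1(0,1;U).$$

It remains to identify $j(v)=\inf\{J(c):v^c=v\}$. This function is convex, and its level sets are weakly compact by Lemma 9(a),(d). For $h\in L^\infty(0,1;U)$, pointwise maximization and the Lévy–Khintchine formula give

$$\sup_c\Big(\int_0^1\langle h,v^c\rangle ds-J(c)\Big)=\int_0^1\Lambda(h_s)\,ds,$$

with maximizer $u=Q^{1/2}h$, $\varphi=e^{\langle h,z\rangle}$. By the Fenchel–Moreau theorem,

$$j(v)=\sup_h\int_0^1\big(\langle h_s,v_s\rangle-\Lambda(h_s)\big)ds=\int_0^1\Lambda^*(v_s)\,ds.$$

For the last equality, fix a dense sequence in $U$ starting with $0$. Let $h_s$ be the best of its first $n$ points, and use continuity of $\Lambda$ and monotone convergence.

For the converse, let $\mathcal C_\eta$ be the set of paths with a jump of norm at least $1$ in $(0,\eta]$. These sets are closed in the Skorokhod topology and decrease to the empty set as $\eta\downarrow0$. Compactness of level sets implies that, for every $R$, the event $\{X^\varepsilon\in\mathcal C_\eta\}$ is $R$-negligible for some $\eta>0$. On the other hand, Corollary 2(a) gives

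$$\mathbb P(X^\varepsilon\in\mathcal C_\eta)\ge1-\exp\Big(-\frac\eta\varepsilon\,\nu\big(\|z\|\ge1/(a\varepsilon)\big)\Big).$$

Hence $r^{-1}\log\nu(\|z\|\ge r)\to-\infty$ as $r\to\infty$, which gives (6). ∎

## 6. Proof of Theorem 5

We build a process whose $k$-th block has size of order $k^{-2/3}$. These sizes are square summable, so the process exists at each fixed time. At suitable random times, fast rotations align the blocks, and the norm becomes large.

### The space

Let $w$ be the probability density on $[-\pi,\pi]$ proportional to $|\theta|^{-1/2}$. The Fourier partial sum operators are uniformly bounded on $L^2(w)$ [Ba]. Working coordinatewise, the same holds on $L^2(w;\ell^2)$, where $\ell^2$ is complex.

Let $e_k(\theta)=e^{ik\theta}$. For integers $d_k$ to be chosen, identify $\mathbb C^{d_k}$ with the first $d_k$ coordinates of $\ell^2$, and set

$$H=\overline{\operatorname{span}}\{e_kz:\ k\ge1,\ z\in\mathbb C^{d_k}\}\subset L^2(w;\ell^2).$$

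We regard $H$ as a real Hilbert space. Each $x\in H$ has an expansion $x=\sum_ke_kC_kx$ with $C_kx\in\mathbb C^{d_k}$. The operators $P_n=\sum_{k\le n}e_kC_k$ are uniformly bounded. Since $\|e_kz\|=\|z\|$, so are the $C_k$. Testing against $e_kz$ gives

$$\|C_k^*z\|\ge\|z\|.\tag{17}$$

Let $v$ be the first unit vector of $\ell^2$. The discrete Fourier basis $(q_{k,j})_{j\le d_k}$ of $\mathbb C^{d_k}$ is orthonormal and satisfies $\langle q_{k,j},v\rangle=d_k^{-1/2}$. The word "diagonal" will refer to this basis.

### The semigroup

Start with $d_1=1$. Given $d_k$, put

$$\lambda_k=k^{4/3}d_k,\qquad h_k=16^{-k}/\lambda_k.$$

Choose a diagonal unitary group $R_k(t)$ on $\mathbb C^{d_k}$ and a finite set $\Theta_k\subset[0,h_k]$ such that every diagonal unitary is within $1/4$ of $R_k(\vartheta)$ for some $\vartheta\in\Theta_k$. This is possible by Kronecker's theorem: take rationally independent frequencies, then multiply them by a large constant. Let $\omega_k$ be the norm of the generator of $R_k$. Choose $d_{k+1}$ so large that

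$$\lambda_{k+1}\ge32(h_k^{-1}+\omega_k).\tag{18}$$

Put $T_k(t)=e^{-\lambda_kt}R_k(t)$ and $S(t)=\sum_ke_kT_k(t)C_k$.

For $t>0$, let $n$ be the number of indices with $\lambda_kt\le1$. By (18),

$$\sum_{k<n}\|T_k(t)-\mathrm{Id}\|\le\sum_{k<n}(\lambda_k+\omega_k)t\le1,\qquad \sum_{k\ge\max(n,1)}\|T_k(t)\|\le2.$$

So $S(t)$ stays within a bounded distance of $P_{n-1}$, interpreted as $0$ when $n\le1$. Thus $S$ is uniformly bounded. The semigroup law and strong continuity hold on finite sums, and hence on $H$.

Moreover, $\|S(t)\|_{HS}\le C\sum_k\sqrt{d_k}\,e^{-\lambda_kt}$. Therefore

$$\int_0^\infty\|S(t)\|_{HS}^2dt\le C\sum_{j,k}\frac{\sqrt{d_jd_k}}{\lambda_j+\lambda_k}\le C\sum_{j,k}(jk)^{-2/3}2^{-|j-k|}<\infty.$$

### Aligning the blocks

Take continuous versions of the finite-dimensional processes

$$X_k(t)=C_kX(t)=\int_0^tT_k(t-s)C_k\,dW(s).$$

Fix $0\le a<b$ and choose $k_0$ with $4/\lambda_{k_0}<b-a$. Set $\tau_{k_0-1}=a$. For $k\ge k_0$, define recursively

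$$\sigma_k=\tau_{k-1}+1/\lambda_k,\qquad X_k(\sigma_k)=\sum_j\zeta_{k,j}q_{k,j},\qquad\tau_k=\sigma_k+\vartheta_k.$$

Here $\vartheta_k$ is the least element of $\Theta_k$ for which $R_k(\vartheta_k)$ is within $1/4$ of $\operatorname{diag}(\bar\zeta_{k,j}/|\zeta_{k,j}|)$, with $0/0=1$. All these times are stopping times with finitely many values, and they lie in $(a,b)$.

For $n\ge k\ge k_0$, (18) gives $\tau_n-\tau_k\le4/\lambda_{k+1}$. Hence $\tau_n-\sigma_k\le2h_k$ and

$$\|T_k(\tau_n-\sigma_k)-R_k(\vartheta_k)\|\le2\lambda_kh_k+4\omega_k/\lambda_{k+1}\le\tfrac14.$$

Each diagonal entry of $T_k(\tau_n-\sigma_k)$ is thus within $1/2$ of $\bar\zeta_{k,j}/|\zeta_{k,j}|$. It follows that

$$\operatorname{Re}\langle T_k(\tau_n-\sigma_k)X_k(\sigma_k),v\rangle\ge\frac1{2\sqrt{d_k}}\sum_j|\zeta_{k,j}|.\tag{19}$$

Conditionally on $\mathcal F_{\tau_{k-1}}$, the variable $\operatorname{Re}\zeta_{k,j}$ is Gaussian. By (17), its conditional variance is

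$$\int_0^{1/\lambda_k}\|C_k^*T_k(t)^*q_{k,j}\|^2dt\ge\frac{1-e^{-2}}{2\lambda_k}.$$

So the right side of (19) has expectation at least $c\sqrt{d_k/\lambda_k}=ck^{-2/3}$, for an absolute constant $c>0$.

The noise arriving after $\sigma_k$ contributes

$$X_k(\tau_n)-T_k(\tau_n-\sigma_k)X_k(\sigma_k)=T_k(\tau_n-\sigma_k)\int_{\sigma_k}^{\tau_n}T_k(\sigma_k-s)C_k\,dW(s).$$

By the Itô isometry, its second moment is at most $Cd_kh_k\le C16^{-k}$. Consequently,

$$\mathbb E\operatorname{Re}\langle X_k(\tau_n),v\rangle\ge ck^{-2/3}-C4^{-k}\qquad(k_0\le k\le n).\tag{20}$$

### Unboundedness

Let $y_n\in H$ represent the real linear functional

$$x\mapsto\frac n2\int_{-1/n}^{1/n}\operatorname{Re}\langle(P_nx)(\theta),v\rangle\,d\theta=\sum_{k\le n}\frac{\sin(k/n)}{k/n}\operatorname{Re}\langle C_kx,v\rangle .$$

By Cauchy–Schwarz,

$$\|y_n\|\le Cn\Big(\int_{-1/n}^{1/n}w^{-1}d\theta\Big)^{1/2}\le Cn^{1/4}.$$

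Define $\mathsf p(y)=\mathbb E\sup_{t\in\mathbb Q\cap(a,b)}|\langle X(t),y\rangle|$. The process $\langle X(t),y_n\rangle$ has a continuous version, so its supremum over rational times dominates its value at $\tau_n$. The weights $\sin(k/n)/(k/n)$ lie in $[\frac12,1]$. The terms with $k<k_0$ contribute at most $\sum_{k<k_0}\mathbb E\sup_{t\le b}\|X_k(t)\|<\infty$ in absolute value. By (20),

$$\mathsf p(y_n)\ge c'n^{1/3}-C_{a,b}$$

with $c'>0$. Since $1/3>1/4$, the function $\mathsf p$ is unbounded on the unit ball.

By Fatou's lemma, $\mathsf p$ is a lower semicontinuous seminorm with values in $[0,\infty]$. The sets $\{\mathsf p\le r\}$ are closed, convex and symmetric. They have empty interior, since otherwise $\mathsf p$ would be bounded near $0$. By Baire's theorem, $\{\mathsf p=\infty\}$ is a dense $G_\delta$.

Finally, if the supremum of the absolute values of a countable centered Gaussian family is finite with positive probability, then it is integrable [LS]. So $\mathsf p(y)=\infty$ forces the supremum to be infinite a.s. Intersecting over rational $a<b$ completes the proof. ∎
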